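\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\xb}{\bar x}
\newcommand{\yb}{\bar y}
\newcommand{\zb}{\bar z}
\newcommand{\ab}{\bar a}
\newcommand{\bb}{\bar b}
\newcommand{\FO}{\mathsf{FO}}
\newcommand{\MSO}{\mathsf{MSO}}
\newcommand{\CMSO}{\mathsf{CMSO}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

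\title{VC density of set systems definable in\\ monadically dependent classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many subsets of $A^{|\xb|}$ can a fixed formula $\varphi(\xb,\yb)$ define, where $A$ is a finite set of elements of a structure? Paszke and Pilipczuk proved the bound $\Oh(|A|^{|\yb|})$ for $\CMSO_1$ on graphs of bounded cliquewidth. We determine the classes of relational structures on which this bound holds for all first-order formulas with colors: they are exactly the classes that do not transduce the $1$-subdivisions of graphs of unbounded average degree. This covers the theorem of Paszke and Pilipczuk, as well as all classes of bounded merge-width or flip-width. On every monadically dependent class we prove the bound $|A|^{|\yb|+o(1)}$, which under this hypothesis was known for graphs and $|\xb|=|\yb|=1$. In both cases all the subsets can be defined with parameters from one set of linear, respectively almost linear, size. We also give matching bounds for individual formulas: on a monadically dependent class the VC density is always an integer $r$, and in the setting of Paszke and Pilipczuk the growth function is $\Theta(n^r)$.
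\end{abstract}

\section{Introduction}

\paragraph*{VC density.}
By the Sauer--Shelah Lemma~\cite{Sauer,Shelah}, a family of sets has finite VC dimension exactly when the number of its traces on $n$-element sets is bounded by a polynomial in $n$. The infimum of the admissible exponents is the \emph{VC density} of the family. It can be far smaller than the VC dimension, and it is the quantity that controls, for instance, the sizes of packings~\cite{Haussler}. For families defined by logical formulas, one hopes that the density depends only on the number of parameters of the formula~\cite{ADHMS}.

\paragraph*{Defining set systems in logic.}
Let $\Cc$ be a non-empty class of relational structures over a common signature. The arities are arbitrary, and the structures are non-empty and may be infinite. Let $\Cc^+$ consist of all expansions of members of $\Cc$ by countably many new unary predicates, called \emph{colors}. Unless another logic is named, a \emph{formula} is a first-order ($\FO$) formula over the signature of $\Cc^+$. For a formula $\varphi(\xb,\yb)$, a structure $M\in\Cc^+$, and a finite set $A\subseteq M$, the \emph{trace} of a tuple $\bb\in M^{|\yb|}$ on $A$ is
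$$\varphi(A,\bb)=\{\ab\in A^{|\xb|}\colon M\models\varphi(\ab,\bb)\}.$$
We write $S^\varphi(M)[A]$ for the family of all traces on $A$. The \emph{growth function} of $\varphi$ on $\Cc$ is
$$\pi_\varphi(n)=\max\{\,|S^\varphi(M)[A]|\ \colon\ M\in\Cc^+,\ A\subseteq M,\ |A|\leq n\,\},$$
and, as in~\cite{PP}, the \emph{VC density} of $\varphi$ is the infimum of all $\alpha$ with $\pi_\varphi(n)=\Oh(n^\alpha)$. If the structures in $\Cc$ are not of bounded size, then $\bigvee_i x=y_i$ has density $|\yb|$. So $|\yb|$ is the best general bound one can aim for.

Grohe and Tur\'an~\cite{GT} showed that $\MSO_1$-formulas have bounded VC dimension on graphs of bounded cliquewidth. Paszke and Pilipczuk~\cite{PP} strengthened this to $\pi_\varphi(n)=\Oh(n^{|\yb|})$, both for $\CMSO_1$ on bounded cliquewidth and for $\CMSO_2$ on bounded treewidth. For $\FO$, the same bound holds on classes of bounded expansion, by a result of Pilipczuk, Siebertz, and Toru\'nczyk~\cite{PST}, and on classes of bounded twin-width, by a result of Gajarsk\'y, Pilipczuk, Przybyszewski, and Toru\'nczyk~\cite{GPPT}. On nowhere dense classes one has the bound $n^{|\yb|+o(1)}$~\cite{PST}.

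All these classes are \emph{monadically dependent}: they do not transduce the class of all graphs. Here $\Cc$ \emph{transduces} a class $\Dd$ of finite graphs if there is a formula $\eta(x,y)$ such that the vertex set of every $H\in\Dd$ can be identified with a subset of some $M\in\Cc^+$, so that distinct vertices $u,v$ are adjacent if and only if $M\models\eta(u,v)$.

For wider classes, the optimal exponent has been established in the case $|\xb|=|\yb|=1$, which is known as neighborhood complexity. Bonamy and Geniet~\cite{BG} proved a linear bound for bounded merge-width. The bound $n^{1+o(1)}$ was proved for monadically stable graph classes by Dreier et al.~\cite{DEMMPT}, and recently for all monadically dependent graph classes by Dreier, M\"ahlmann, McCarty, Pilipczuk, and Toru\'nczyk~\cite{DMMPT}. For tuples, Dreier, M\"ahlmann, and Toru\'nczyk~\cite{DMT} showed that in a monadically dependent graph class, $k$-tuples have $|A|^{\Oh(1)}$ types of any fixed quantifier rank over $A$. The exponent in their statement depends on the class, on $k$, and on the rank. This bound is the basis of their model checking algorithm.

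\paragraph*{Our contribution.}
We obtain the exponent $|\yb|$ for all formulas and all monadically dependent classes, and we characterize when no error term is needed. Call $\Cc$ \emph{thin} if, whenever $\Cc$ transduces the class of $1$-subdivisions of the graphs in a class $\Dd$, the graphs in $\Dd$ have bounded average degree. A condition of this kind was proposed as a dense analogue of bounded expansion in~\cite{GPT}. Thin classes are monadically dependent. Graph classes of bounded flip-width are thin (Lemma~\ref{lem:fw}), and they include those of bounded expansion, twin-width, or merge-width.

We prove more than a bound on the number of traces. A set $W\subseteq M$ is a \emph{$\varphi$-core} of $A$ if every member of $S^\varphi(M)[A]$ is the trace of a tuple from $W^{|\yb|}$.

\begin{theorem}\label{thm:upper}
Let $\Cc$ be a class of relational structures and $\varphi(\xb,\yb)$ a formula. Suppose that
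\begin{itemize}[nosep]
\item[(i)] $\Cc$ is monadically dependent and $\eps>0$; or
\item[(ii)] $\Cc$ is thin and $\eps=0$.
\end{itemize}
Then there is a constant $c$ such that in every $M\in\Cc^+$, every non-empty finite set $A$ has a $\varphi$-core of size at most $c|A|^{1+\eps}$. Moreover,
$$\pi_\varphi(n)=\Oh(n^{|\yb|+\eps}).$$
\end{theorem}

Since the signature is arbitrary, a formula of a stronger logic can be treated as a new relation. In this way part (ii) contains the upper bounds of~\cite{PP}; see Section~\ref{sec:width}. As far as we know, the exponent $|\yb|$ is new already for monadically stable graph classes and for classes of bounded merge-width. Any $n$ tuples have at most $|\xb|n$ entries, so the bounds also hold for traces on arbitrary sets of $n$ tuples. In particular, in a monadically NIP theory every formula $\varphi(\xb,\yb)$ has VC density at most $|\yb|$ in the sense of~\cite{ADHMS}.

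By iterating cores, we also get the optimal exponent in the type-counting theorem of~\cite{DMT}. The \emph{rank-$q$ type} of a tuple over $A$ is the set of formulas of quantifier rank at most $q$, with any number of parameters from $A$, that the tuple satisfies.

\begin{corollary}\label{cor:types}
Let $\Cc$ and $\eps$ be as in Theorem~\ref{thm:upper}, with $\Cc$ over a finite signature, and fix $k$ and $q$. In every $M\in\Cc$, the $k$-tuples have $\Oh(|A|^{k+\eps})$ rank-$q$ types over any non-empty finite set $A$.
\end{corollary}

We turn to lower bounds. An easy argument shows that neither hypothesis of Theorem~\ref{thm:upper} can be weakened, so both parts are characterizations.

\begin{proposition}\label{prop:converse}
If $\Cc$ is not monadically dependent, then $\pi_\eta(n)=2^n$ for some formula $\eta(x,y)$. If $\Cc$ is not thin, then $\pi_\eta(n)/n$ is unbounded for some formula $\eta(x,y)$.
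\end{proposition}

A particular formula may of course have density below $|\yb|$. In general, VC densities of formulas can be fractional~\cite{ADHMS}. Our second main result rules this out under monadic dependence.

\begin{theorem}\label{thm:exact}
Let $\Cc$ be monadically dependent and let $\varphi(\xb,\yb)$ be a formula. Then there is an integer $r$ with $0\leq r\leq|\yb|$ such that $\pi_\varphi(n)=n^{r+o(1)}$. If $\Cc$ is thin and some relation symbol is a linear order in every member of $\Cc$, then $\pi_\varphi(n)=\Theta(n^r)$.
\end{theorem}

This gives the exact order of growth in the settings of~\cite{PP} and~\cite{GPPT}.

\begin{corollary}\label{cor:width}
Let $\Cc$ be a class of graphs, and let the free variables of $\varphi(\xb,\yb)$ range over vertices. Then $\pi_\varphi(n)=\Theta(n^r)$ for an integer $0\leq r\leq|\yb|$ in each of the following cases:
\begin{itemize}[nosep]
\item[(i)] $\varphi$ is in $\CMSO_1$ and $\Cc$ has bounded cliquewidth;
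\item[(ii)] $\varphi$ is in $\CMSO_2$ and $\Cc$ has bounded treewidth;
\item[(iii)] $\varphi$ is in $\FO$ and $\Cc$ has bounded twin-width.
\end{itemize}
\end{corollary}

Related integrality results are known for subgraph counts in nowhere dense classes~\cite{NOdM}, for the number of answers to $\MSO$ queries on trees~\cite{GLN}, and for semilinear set systems~\cite{BT}.

The proofs of Theorems~\ref{thm:upper} and~\ref{thm:exact} use no decompositions and no locality. For $|\yb|=1$ we follow the scheme of~\cite{DMMPT}, which builds on~\cite{DEMMPT}: a definable partition is refined, using nearly equal traces and random sampling, so that the VC dimension of every part drops. We add an induction on $|\xb|$ that lets the scheme handle tuples. We also remove its two logarithmic losses, which is necessary for part (ii). The passage to longer tuples $\yb$ is a separate argument based on teaching sets. It was inspired by their use in the work of Eshel and Kaplan~\cite{EK} on definability of types.

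\section{Preliminaries}

\subsection{Vapnik-Chervonenkis parameters}

We write $[t]=\{1,\ldots,t\}$. For a family $\Fc$ of subsets of a finite set $R$ and for $Y\subseteq R$, let $\Fc[Y]=\{S\cap Y\colon S\in\Fc\}$. The family \emph{shatters} $Y$ if $\Fc[Y]$ contains all subsets of $Y$, and its \emph{VC dimension} is the largest size of a shattered set. Note that every non-empty family shatters the empty set. We need three known facts.

\begin{lemma}\label{lem:vc}
Let $\Fc$ be a non-empty family of subsets of a finite set $R$, of VC dimension at most $d$, where $d\geq1$.
\begin{enumerate}[nosep,label=(\alph*)]
\item (Sauer--Shelah Lemma~\cite{Sauer,Shelah}.) We have $|\Fc|\leq(|R|+1)^d$.
\item (Teaching sets~\cite{CCT}.) There are $S\in\Fc$ and $Y\subseteq R$, with $|Y|$ bounded by a function of $d$ alone, such that $S'\cap Y\neq S\cap Y$ for all $S'\in\Fc\setminus\{S\}$.
\item (Packing Lemma~\cite{Haussler}, in the form given in~\cite{Mustafa}.) If $|S\triangle S'|\geq\delta>0$ for all distinct $S,S'\in\Fc$, then $|\Fc|\leq 2|\Fc[Y]|$ for some $Y\subseteq R$ with $|Y|\leq 4d|R|/\delta$.
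\end{enumerate}
\end{lemma}

For $m=1$, the next lemma is the bound of Haussler, Littlestone, and Warmuth on one-inclusion graphs~\cite{HLW}. The proof combines the polynomial proof of the Sauer--Shelah Lemma~\cite{Smolensky} with a count of basis elements used by Pabbaraju~\cite{Pabbaraju}; see also~\cite[Lemma~4.7]{Li}.

\begin{lemma}\label{lem:deletion}
Let $X$ be finite and let $\Fc$ be a family of subsets of $X^m$ of VC dimension at most $d$. Then
$$\sum_{a\in X}\bigl(|\Fc|-|\Fc[(X\setminus\{a\})^m]|\bigr)\leq md\,|\Fc|.$$
\end{lemma}
\begin{proof}
For $u\in X^m$, let $e_u\colon\Fc\to\mathbb{R}$ be the indicator of containing $u$. For $Y\subseteq X^m$, let $e_Y=\prod_{u\in Y}e_u$. The functions $e_Y$ span $\mathbb{R}^\Fc$. If $|Y|>d$, then some $Y_0\subseteq Y$ is missing from $\Fc[Y]$, so $\prod_{u\in Y_0}e_u\prod_{u\in Y\setminus Y_0}(1-e_u)=0$. This expresses $e_Y$ as a linear combination of functions $e_{Y'}$ with $Y'\subsetneq Y$. Hence $\mathbb{R}^\Fc$ has a basis $e_{Y_1},\ldots,e_{Y_{|\Fc|}}$ with all $|Y_i|\leq d$.

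Fix $a\in X$. The functions $e_{Y_i}$ with $Y_i\subseteq(X\setminus\{a\})^m$ are linearly independent and factor through $\Fc[(X\setminus\{a\})^m]$, so their number is at most the size of that family. Thus the summand for $a$ is at most the number of indices $i$ such that $a$ occurs in a tuple of $Y_i$. Each $i$ is counted for at most $md$ elements $a$.
\end{proof}

\subsection{Definability and transductions}

A formula mentions finitely many colors, and $\Cc^+$ contains all colorings. So at any point of a proof we may \emph{mark} a subset of the structure with a color not used so far. We call a relation \emph{definable} if, after such markings, it is defined by a formula that does not depend on the particular structure or on the sets involved.

The following lemma goes back to Baldwin and Shelah~\cite{BS}. We derive it for our definitions.

\begin{lemma}\label{lem:nip}
If $\Cc$ is monadically dependent, then for every formula $\varphi(\xb,\yb)$ there is $d$ such that every family $S^\varphi(M)[A]$ with $M\in\Cc^+$, viewed as a family of subsets of $A^{|\xb|}$, has VC dimension at most $d$.
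\end{lemma}
\begin{proof}
Otherwise $\varphi$ has the independence property in an ultraproduct of members of $\Cc^+$. By~\cite{Simon}, if a theory has the independence property, then this is witnessed by a formula with parameters in two single variables. By \L{}o\'s's theorem, there is therefore a formula $\psi(x,y,\zb)$ such that for every $t$, for some $M\in\Cc^+$ and some tuple $\bar c$, the sets defined by $\psi(x,b,\bar c)$ for $b\in M$ shatter $t$ elements. Take any graph on these elements. Mark each entry of $\bar c$ with its own color. With one more color, mark for every edge one element $b$ whose trace is this edge. Distinct $u,v$ are now adjacent if and only if $\psi(u,b,\bar c)\wedge\psi(v,b,\bar c)$ holds for a marked $b$. So $\Cc$ transduces all graphs, a contradiction.
\end{proof}

The next two lemmas are also standard.

\begin{lemma}\label{lem:subdiv}
Suppose that $\Cc$ is monadically dependent and transduces the $1$-subdivisions of the graphs in $\Dd$. Then for every $\eps>0$ we have $|E(H)|=\Oh(|V(H)|^{1+\eps})$ for $H\in\Dd$.
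\end{lemma}
\begin{proof}
For every $\eps>0$ there is $p$ such that, for every $t$, all sufficiently large $n$-vertex graphs with at least $n^{1+\eps}$ edges contain a subdivision of $K_t$ whose paths have length at most $p$~\cite{Jiang}. If the lemma fails for $\eps$, then for every $t$ some $H\in\Dd$ contains such a subdivision. Let $F$ be any graph on its $t$ branch vertices. In the $1$-subdivision of $H$, mark the internal vertices of the paths that correspond to edges of $F$. Two branch vertices are adjacent in $F$ if and only if they are joined by a path of length at most $2p$ whose internal vertices are marked. This is a first-order condition, so $\Cc$ transduces all graphs, a contradiction.
\end{proof}

\begin{lemma}\label{lem:fw}
If every graph class transduced by $\Cc$ has bounded flip-width, then $\Cc$ is thin. In particular, graph classes of bounded flip-width are thin.
\end{lemma}
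\begin{proof}
A $1$-subdivision has no $K_{2,2}$ subgraph, and a class of bounded flip-width without $K_{2,2}$ subgraphs has bounded expansion~\cite{Torunczyk}. If the $1$-subdivisions of the graphs in $\Dd$ form a class of bounded expansion, then by definition $\Dd$ has bounded average degree. The second assertion holds because transductions preserve bounded flip-width~\cite{Torunczyk}.
\end{proof}

Bounded flip-width is implied by bounded cliquewidth, twin-width, or expansion~\cite{Torunczyk}, and by bounded merge-width~\cite{DT}.

\subsection{Small functions}

We treat the two parts of Theorem~\ref{thm:upper} together, by working in one of two regimes.
\begin{itemize}[nosep]
\item In the \emph{dependent regime}, $\Cc$ is monadically dependent, and a non-decreasing function $h\colon[1,\infty)\to[1,\infty)$ is \emph{small} if $h(n)=\Oh(n^\eps)$ for every $\eps>0$.
\item In the \emph{thin regime}, $\Cc$ is thin, and such a function is \emph{small} if it is bounded.
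\end{itemize}
In both regimes, small functions are closed under sums, under products, and under substituting a non-decreasing, polynomially bounded function for the argument. We write $\Ot(f(n))$ for a quantity that is at most $f(n)h(n)$ for all $n\geq1$, where $h$ is small and depends only on $\Cc$ and on the formulas involved. Statements with this notation are asserted in both regimes.

\section{Upper bounds}

We prove Theorem~\ref{thm:upper} in three steps. We first consider intersections of equivalence relations, then formulas with $|\yb|=1$, and finally arbitrary formulas.

\subsection{Equivalence relations}

Two equivalence relations with $n$ classes each may intersect in $n^2$ classes. For definable relations, the number is much lower.

\begin{lemma}\label{lem:meet}
Fix formulas $\alpha_1(y,y'),\ldots,\alpha_p(y,y')$. Let $M\in\Cc^+$, let $B\subseteq M$ be finite, and suppose that each $\alpha_i$ defines on $B$ an equivalence relation with at most $n$ classes. Then the intersection of these relations has $\Ot(n)$ classes.
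\end{lemma}
\begin{proof}
By iteration, it suffices to treat $p=2$. We may assume that $B$ has one element in each class of the intersection. Let $R_1$ be a set of representatives of the $\alpha_1$-classes of $B$, and let $R_2$ be a set of representatives of the $\alpha_2$-classes of $B\setminus R_1$. Join each $b\in B\setminus(R_1\cup R_2)$ to its representative in $R_1$ and to its representative in $R_2$. The resulting graph on $B$ is definable after marking $R_1$ and $R_2$. Distinct elements $b$ have distinct pairs of representatives. So this graph is the $1$-subdivision of a simple graph $H$ with at most $2n$ vertices and at least $|B|-2n$ edges.

Thus $\Cc$ transduces the $1$-subdivisions of all graphs $H$ arising in this way. We get $|B|=\Ot(n)$ from the definition of thinness in the thin regime, and from Lemma~\ref{lem:subdiv} in the dependent regime.
\end{proof}

\subsection{One parameter variable}

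\begin{theorem}\label{thm:one}
For every formula $\varphi(\xb,y)$ we have $\pi_\varphi(n)=\Ot(n)$.
\end{theorem}
\begin{proof}
We use induction on $m=|\xb|$, for all formulas at once. For $m=0$ there are at most two traces. Let $m\geq1$, and let $d\geq1$ be a bound given by Lemma~\ref{lem:nip} for $\varphi$.

Call a non-empty finite subset $A$ of some $M\in\Cc^+$ \emph{extremal with ratio $\rho$} if
$$|S^\varphi(M)[A]|=\rho|A|\qquad\text{and}\qquad|S^\varphi(M)[X]|\leq\rho|X|\quad\text{for all non-empty }X\subseteq A.$$
In any non-empty finite set, a non-empty subset that maximizes the number of traces per element is extremal. Since small functions are non-decreasing, it is enough to bound the ratio of an extremal set by a small function of its size.

\begin{claim}\label{cl:main}
For each $j\in\{0,\ldots,d+1\}$ there are a formula $\alpha_j(y,y')$ and a small function $h_j$ with the following property. Let $A\subseteq M$ be extremal with ratio $\rho>h_j(n)$, where $n=|A|$. Then there are a set $A_j\subseteq A$, a finite set $B_j\subseteq M$, and an equivalence relation $\sim_j$ on $B_j$ such that:
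\begin{enumerate}[nosep,label=(\alph*)]
\item $\sim_j$ has at most $n\,h_j(n)$ classes, and is defined on $B_j$ by $\alpha_j$ under some interpretation of the colors not occurring in $\varphi$;
\item $|B_j|\geq\rho n/h_j(n)$;
\item for each class $P$ of $\sim_j$, the traces $\varphi(A_j,b)$ for $b\in P$ are pairwise distinct and shatter no set of $d+1-j$ tuples.
\end{enumerate}
\end{claim}

For $j=d+1$, conditions (b) and (c) contradict each other, because a non-empty family shatters the empty set. So the claim gives $\rho\leq h_{d+1}(n)$ for all extremal sets, as required.

We prove the claim by induction on $j$. For $j=0$, let $A_0=A$, let $B_0$ contain one element for each trace on $A$, let $\sim_0$ have a single class, and put $h_0=1$. Now let $j\leq d$ and assume the claim for $j$. We will choose $h_{j+1}\geq h_j$, so we may suppose that $A_j$, $B_j$, and $\sim_j$ are given. Write $h=h_j(n)$.

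\medskip\noindent\emph{Step 1: choosing $A_{j+1}$.}
For $X\subseteq A_j$ and $b,b'\in B_j$, write $b\approx_X b'$ if $b\sim_j b'$ and $\varphi(X,b)=\varphi(X,b')$. Let $N(X)$ be the number of classes of $\approx_X$. By (c), $N(A_j)=|B_j|$.

The relation $\approx_X$ is the intersection of two definable equivalence relations. By (a) and extremality, each of them has at most $\rho|X|+nh$ classes. This number is polynomially bounded in $n$, since $\rho n\leq(n^m+1)^d$ by Lemma~\ref{lem:vc}(a). Hence Lemma~\ref{lem:meet} gives a small function $g=g(n)$, depending only on $\Cc$, $\varphi$, and $j$, such that
$$N(X)\leq g\cdot(\rho|X|+nh).$$
We will choose $h_{j+1}(n)\geq4gh^2$, so we may assume $\rho>4gh^2$. Put $s=n/(4gh)$. Whenever $|X|\leq s$, we have
$$N(X)\leq\frac{\rho n}{4h}+gnh\leq\frac{\rho n}{2h}\leq\frac{|B_j|}{2}.$$

Define
$$L(X)=\sum_{a\in X}\bigl(N(X)-N(X\setminus\{a\})\bigr).$$
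Start with $X=A_j$. As long as $|X|>s$, delete an element of $X$ whose deletion decreases $N$ the least; this decrease is at most $L(X)/s$. There are at most $n$ deletions, and together they decrease $N$ by at least $|B_j|/2$. So some set $X$ met in the process satisfies
\begin{equation}\label{eq:loss}
L(X)\geq\frac{s|B_j|}{2n}=\frac{|B_j|}{8gh}.
\end{equation}
Fix this set $X$ and put $A_{j+1}=X$.

\medskip\noindent\emph{Step 2: choosing $B_{j+1}$.}
Let $B'\subseteq B_j$ be a set of representatives of the classes of $\approx_X$. For $a\in X$, call two distinct elements $b,b'\in B'$ \emph{$a$-mates} if $b\approx_{X\setminus\{a\}}b'$. Say that $a$ is \emph{critical} for $b$ if $b$ has an $a$-mate. Let $B''$ consist of those $b\in B'$ for which some element is critical.

The difference $N(X)-N(X\setminus\{a\})$ is the sum of $|K|-1$ over the classes $K$ of $\approx_{X\setminus\{a\}}$ on $B'$. Every class with $|K|\geq2$ is contained in $B''\cap P$ for a single class $P$ of $\sim_j$. Apply Lemma~\ref{lem:deletion} to the traces on $X$ of the elements of $B''\cap P$, which are pairwise distinct, and sum over $P$. This yields
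\begin{equation}\label{eq:sparse}
L(X)\leq md\,|B''|.
\end{equation}
Since $|K|\leq2(|K|-1)$ for $|K|\geq2$, there are at most $2L(X)\leq2md|B''|$ pairs $(a,b)$ with $a$ critical for $b$. So at least half of the members of $B''$ have at most $q=4md$ critical elements.

Choose $Z\subseteq X$ by taking each element independently with probability $p=1/(2q)$. If $b$ has between $1$ and $q$ critical elements, then exactly one of them lies in $Z$ with probability at least $p(1-qp)=1/(4q)$. Let $B_{j+1}$ be the set of those $b\in B''$ that have exactly one critical element in $Z$, and denote this element by $f(b)$. By \eqref{eq:loss}, \eqref{eq:sparse}, and (b), we can fix $Z$ so that
\begin{equation}\label{eq:size}
|B_{j+1}|\geq\frac{|B''|}{8q}\geq\frac{\rho n}{256\,m^2d^2gh^2}.
\end{equation}
After marking $X$, $B'$, and $Z$, both the ternary relation ``$b$ and $b'$ are $a$-mates'' and the function $f$ are definable.

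\medskip\noindent\emph{Step 3: choosing $\sim_{j+1}$.}
For $a\in X$, let $T_a$ be the set of tuples in $X^m$ in which $a$ occurs. For $b\in B_{j+1}$, put
$$I(b)=\varphi(X,b)\cap T_{f(b)},\qquad D(b)=\bigcup_{b'\text{ an $f(b)$-mate of }b}\varphi(X,b)\,\triangle\,\varphi(X,b').$$
The traces on $X$ of two $a$-mates are distinct and agree outside $T_a$. Hence $D(b)$ is a non-empty subset of $T_{f(b)}$. For $b,b'\in B_{j+1}$, declare $b\sim_{j+1}b'$ if
$$b\sim_jb',\qquad f(b)=f(b'),\qquad I(b)=I(b'),\qquad\text{and}\qquad D(b)=D(b').$$

To count the classes, let $\xb'$ be a tuple of $m-1$ variables. For $i\in[m]$, let $\varphi_i(\xb',y)$ state that inserting $f(y)$ into $\xb'$ at position $i$ gives a tuple of $I(y)$, and let $\psi_i(\xb',y)$ state the same for $D(y)$. Then $\sim_{j+1}$ is the intersection of $2m+2$ definable equivalence relations on $B_{j+1}$:
\begin{itemize}[nosep]
\item the relation $\sim_j$, which has at most $nh$ classes;
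\item having the same value of $f$, which has at most $n$ classes; and
\item for each of the formulas $\varphi_i$ and $\psi_i$, having the same trace on $X$.
\end{itemize}
By the induction on $m$, each relation of the last kind has $\Ot(n)$ classes. So $\sim_{j+1}$ is defined by a fixed formula $\alpha_{j+1}$, and by Lemma~\ref{lem:meet} it has $\Ot(n)$ classes. Together with \eqref{eq:size}, this gives (a) and (b) for a suitable small function $h_{j+1}$ with $h_{j+1}(n)\geq256\,m^2d^2gh^2$.

It remains to check (c). Let $P'$ be a class of $\sim_{j+1}$, and let $P$ be the class of $\sim_j$ containing it. The members of $P'$ have distinct traces on $X$, because $P'\subseteq B'\cap P$. Let $a$ and $D$ be the common values of $f(b)$ and $D(b)$ for $b\in P'$, and pick $u\in D\subseteq T_a$. Suppose that the traces of $P'$ shatter a set $Y\subseteq X^m$ of size $d-j$. They all agree on $T_a$, so $Y\cap T_a=\emptyset$. Every $b\in P'$ has an $a$-mate $b'\in P$ whose trace differs from that of $b$ at $u$, and these two traces agree on $Y$. Therefore the traces of $P$ shatter $Y\cup\{u\}$, a set of $d+1-j$ tuples. This contradicts (c) for $j$, and finishes the proof of Claim~\ref{cl:main} and of the theorem.
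\end{proof}

\subsection{Many parameter variables}

We build a core one coordinate at a time. In a minimal set of values for a coordinate, every value is indispensable for some trace. Teaching sets then allow us to tell the values apart by formulas with one parameter variable.

\begin{theorem}\label{thm:core}
Fix a formula $\varphi(\xb,\yb)$. In every $M\in\Cc^+$, every set $A$ of size at most $n$ has a $\varphi$-core of size $\Ot(n)$.
\end{theorem}
\begin{proof}
Let $k=|\yb|$ and $\Fc=S^\varphi(M)[A]$. By Lemmas~\ref{lem:nip} and~\ref{lem:vc}(b), there is a constant $s\geq1$ such that every non-empty subfamily of $\Fc$ has a member distinguished from all its other members by a set of at most $s$ tuples.

For $i=1,\ldots,k$ in turn, choose an inclusion-wise minimal finite set $W_i$ such that every member of $\Fc$ is the trace of a tuple in
$$W_1\times\cdots\times W_i\times M^{k-i}.$$
This is possible because $\Fc$ is finite. The union of the sets $W_i$ is a core, so it suffices to show that $|W_i|=\Ot(n)$ for each $i$.

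Fix $i$ and call the tuples in the above product \emph{admissible}. For $w\in W_i$, let $\Fc_w$ consist of those $S\in\Fc$ for which every admissible tuple with trace $S$ has $w$ as its $i$th entry. The families $\Fc_w$ are pairwise disjoint, and by the minimality of $W_i$ they are non-empty. For $\sigma\subseteq[s]$, let $\theta_\sigma(\xb_1,\ldots,\xb_s,y)$ state that there is an admissible tuple $\bb$ such that
\begin{itemize}[nosep]
\item every admissible tuple with the same trace on $A$ as $\bb$ has $y$ as its $i$th entry; and
\item for each $\ell\in[s]$, the formula $\varphi(\xb_\ell,\bb)$ holds if and only if $\ell\in\sigma$.
\end{itemize}
This is first-order once $A,W_1,\ldots,W_i$ are marked. For tuples $\ab_1,\ldots,\ab_s$ over $A$, the formula $\theta_\sigma(\ab_1,\ldots,\ab_s,w)$ holds exactly when some $S\in\Fc_w$ satisfies $\{\ell\colon\ab_\ell\in S\}=\sigma$.

Consider distinct $w,w'\in W_i$. Some $S\in\Fc_w\cup\Fc_{w'}$ is distinguished from all other members of this union by tuples $\ab_1,\ldots,\ab_s$ over $A$, listed with repetitions if needed. Say $S\in\Fc_w$, and put $\sigma=\{\ell\colon\ab_\ell\in S\}$. Then $\theta_\sigma(\ab_1,\ldots,\ab_s,y)$ holds for $y=w$. It fails for $y=w'$, because $S\notin\Fc_{w'}$.

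Consequently, equality on $W_i$ is the intersection of the $2^s$ definable equivalence relations ``having the same $\theta_\sigma$-trace on $A$''. Each has $\Ot(n)$ classes by Theorem~\ref{thm:one}, so $|W_i|=\Ot(n)$ by Lemma~\ref{lem:meet}.
\end{proof}

If $W$ is a core of $A$, then $|S^\varphi(M)[A]|\leq|W|^{|\yb|}$. Hence $\pi_\varphi(n)=\Ot(n^{|\yb|})$, and the two regimes give the two parts of Theorem~\ref{thm:upper}.

\begin{proof}[Proof of Corollary~\ref{cor:types}]
One-element structures are trivial, and enlarging $A$ only refines the types, so we may assume $n=|A|\geq2$. Write $\bb\equiv_q\bb'$ if the two tuples have the same rank-$q$ type over $A$. Recall that $\bb\equiv_{q+1}\bb'$ holds if and only if for every $c$ there is $c'$ with $\bb c\equiv_q\bb'c'$, and vice versa. As the signature is finite, $\equiv_0$ is definable on tuples of any fixed length after marking $A$. Hence so is every $\equiv_q$.

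We show by induction on $q$ that for every $k$ there is a set $W$ of size $\Ot(n)$ such that $W^k$ meets every class of $\equiv_q$ on $M^k$. This implies the corollary. For $q=0$, let $\xb$ be longer than all arities, and let $\varphi_1,\ldots,\varphi_p$ be all atomic formulas in the variables $\xb,\yb$. Consider $\bigvee_{i\in[p]}(z_0=z_i\wedge\varphi_i)$, with parameter variables $\yb$. Since $|A|\geq2$, the trace of a tuple on $A$ with respect to this formula determines its rank-$0$ type. So we can take a core of $A$.

For the inductive step, let $W'$ be the set obtained for $q$ and $k+1$. Let $\varphi(\xb,\yb)$ be the formula $\exists z\,(\xb\equiv_q\yb z)$, where $|\xb|=k+1$. The trace $\varphi(W',\bb)$ determines the set of rank-$q$ types of the tuples $\bb c$, and thus the rank-$(q+1)$ type of $\bb$. So we can take a $\varphi$-core of $W'$, of size $\Ot(n)$ by Theorem~\ref{thm:core}.
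\end{proof}

\section{Lower bounds}

Proposition~\ref{prop:converse} is immediate from the definitions. If a formula $\eta$ transduces all graphs, then it transduces the incidence graph between an $n$-element set and all its subsets, so $\pi_\eta(n)=2^n$. If $\eta$ transduces the $1$-subdivision of $H$, then the subdividing vertices have distinct traces on $V(H)$, so $\pi_\eta(|V(H)|)\geq|E(H)|$.

The rest of the section is devoted to Theorem~\ref{thm:exact}. We show that a definable relation can have many tuples over a small set only if it contains grids of the appropriate dimension. We then apply this to a relation that selects representatives of traces.

\subsection{Grids}

For a formula $\chi(\zb)$, let $\chi(M)$ be the set of tuples satisfying it in $M$.

\begin{definition}
An \emph{$r$-grid of side $t$} for $\chi$ is an injective map $\gamma\colon[t]^r\to\chi(M)$, for some $M\in\Cc^+$, such that each entry of $\gamma(\xi)$ depends on at most one coordinate of $\xi$. We say that $\chi$ \emph{has $r$-grids} if it has one of every side.
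\end{definition}

Such a grid consists of $t^r$ tuples over at most $|\zb|t$ elements. By injectivity, if $\chi$ has $r$-grids, then $r\leq|\zb|$. We first show that grids can be lifted along projections.

\begin{lemma}\label{lem:lift}
Let $r\geq1$. If $\exists y\,\chi(\zb,y)$ has $r$-grids, then so does $\chi(\zb,y)$.
\end{lemma}
\begin{proof}
Fix a large $t$. Take a grid $\gamma$ for $\exists y\,\chi$ of much larger side $t'$. For each $\zeta\in[t']^r$, choose $w_\zeta$ such that $\chi(\gamma(\zeta),w_\zeta)$ holds. A \emph{box} is a product of $r$ two-element subsets of $[t']$; we identify it with $[2]^r$ preserving the orders. Label each box by the table of truth values of $\chi(\gamma(\xi),w_\zeta)$ for $\xi,\zeta$ in the box. The number of labels depends only on $r$. By the Product Ramsey Theorem~\cite{GRS}, if $t'$ is large enough, there are sets $I_1,\ldots,I_r$ of size $t+1$ such that all boxes inside $I_1\times\cdots\times I_r$ have the same label.

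Discard the largest element of each $I_i$ and identify the rest with $[t]$. Any $\xi,\zeta\in[t]^r$ lie in a common box, where we use the discarded element in each coordinate with $\xi_i=\zeta_i$. Their positions in this box are determined by the signs of the differences $\xi_i-\zeta_i$. So there is a predicate $Q$ on $\{-1,0,1\}^r$ such that
$$M\models\chi(\gamma(\xi),w_\zeta)\iff Q\bigl(\operatorname{sgn}(\xi_1-\zeta_1),\ldots,\operatorname{sgn}(\xi_r-\zeta_r)\bigr),$$
and $Q(0,\ldots,0)$ is true.

For $\zeta\in\{2,\ldots,t-1\}^r$, let $S_\zeta$ be the set of those $\xi\in[t]^r$ for which $\chi(\gamma(\xi),w_\zeta)$ holds. Call $p$ an \emph{$i$-break} of $S_\zeta$ if membership in $S_\zeta$ changes, for some point, when its $i$th coordinate is increased from $p$ to $p+1$. All $i$-breaks lie in $\{\zeta_i-1,\zeta_i\}$. If $Q$ depends on its $i$th argument, then there is at least one, so $S_\zeta$ determines $\zeta_i$ up to two possibilities. Thus, if $Q$ depends on two of its arguments, there are at least $(t-2)^2/4$ distinct sets $S_\zeta$. The elements $w_\zeta$ then have that many $\chi$-traces on a set of at most $|\zb|t$ elements. For large $t$, this contradicts Theorem~\ref{thm:one}.

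So for some $i$, the value of $Q$ is determined by its $i$th argument. Then $\xi\mapsto(\gamma(\xi),w_{(\xi_i,\ldots,\xi_i)})$ is an $r$-grid of side $t$ for $\chi$.
\end{proof}

In the next proof we use the Packing Lemma to find an element of low degree, as was done by Fox et al.~\cite{FPSSZ} for Zarankiewicz's problem.

\begin{lemma}\label{lem:grids}
Let $r\geq0$, and suppose that $\chi(z_1,\ldots,z_k)$ does not have $(r+1)$-grids. Then $|\chi(M)\cap A^k|=\Ot(n^r)$ for all $M\in\Cc^+$ and all $A\subseteq M$ of size at most $n$.
\end{lemma}
\begin{proof}
We use induction on $k$, for all $r$ and $\chi$ at once. Fix $t$ such that $\chi$ has no $(r+1)$-grid of side $t$. If $k=0$ or $r=0$, then $|\chi(M)|\leq t$. So let $k,r\geq1$.

It suffices to prove the following. If $A_1,\ldots,A_k\subseteq M$ are finite and non-empty, and $A_i$ is a largest one, of size $\nu$, then some $a\in A_i$ is the $i$th entry of only $\Ot(\nu^{r-1})$ tuples of $\chi(M)\cap(A_1\times\cdots\times A_k)$. Indeed, we can start with $A_1=\cdots=A_k=A$ and repeatedly delete such an element from its set. After at most $kn$ deletions, each removing $\Ot(n^{r-1})$ tuples, the product is empty.

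For $a\in A_i$, let $R_a$ be the set of tuples in $\prod_{j\neq i}A_j$ that satisfy $\chi$ when $a$ is inserted at position $i$. Let $R=\bigcup_aR_a$. By Lemma~\ref{lem:lift}, the formula $\exists z_i\,\chi$ does not have $(r+1)$-grids, so by induction
\begin{equation}\label{eq:union}
|R|=\Ot(\nu^r).
\end{equation}
Next, let $U$ be a new color, and consider the formula ``$U$ has at least $t$ elements, and $\chi$ holds for all $z_i\in U$''. It has no $r$-grid of side $t$. Otherwise, letting $z_i$ range over $t$ elements of $U$ along a new coordinate would give an $(r+1)$-grid of side $t$ for $\chi$. So by induction
\begin{equation}\label{eq:inter}
|R_{a_1}\cap\cdots\cap R_{a_t}|=\Ot(\nu^{r-1})\qquad\text{for all distinct }a_1,\ldots,a_t\in A_i.
\end{equation}

By Lemma~\ref{lem:nip}, the family $\Fc=\{R_a\colon a\in A_i\}$ has VC dimension at most some constant $d\geq1$. By Theorem~\ref{thm:one}, there is a small function $g=g(\nu)$ such that $|\Fc[Y]|\leq g\ell$ whenever $Y\subseteq R$, $|Y|\leq\ell$, and $1\leq\ell\leq\nu$. Put $\ell=\nu/(2tg)$. If $\ell<1$, then $\nu<2tg$, so \eqref{eq:union} gives $|R|=\Ot(\nu^{r-1})$ and any $a$ will do. The same is true if $R$ is empty.

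Otherwise, put $\delta=4d|R|/\ell$, which is $\Ot(\nu^{r-1})$ by \eqref{eq:union}. Take a maximal subfamily of $\Fc$ in which all pairwise symmetric differences have size at least $\delta$. By Lemma~\ref{lem:vc}(c), it has at most $2g\ell=\nu/t$ members. By maximality, every $R_a$ differs from one of them in fewer than $\delta$ tuples. Hence there are distinct $a_1,\ldots,a_t\in A_i$ for which this member is the same, and then
$$|R_{a_1}|\leq|R_{a_1}\cap\cdots\cap R_{a_t}|+2t\delta=\Ot(\nu^{r-1})$$
by \eqref{eq:inter}.
\end{proof}

\subsection{Monadically dependent classes}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We work in the dependent regime for the first assertion and in the thin regime for the second. Let $k=|\yb|$; we may assume $k\geq1$. Call two tuples $\bb,\bb'\in M^k$ \emph{equivalent} if $M\models\forall\xb\,(\varphi(\xb,\bb)\leftrightarrow\varphi(\xb,\bb'))$. Let $U_1,\ldots,U_k$ be new colors. Let $\chi(\yb)$ state that $\yb\in U_1\times\cdots\times U_k$ and that, among the tuples of this product equivalent to it, $\yb$ is
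\begin{itemize}[nosep]
\item the only one, for the first assertion;
\item the lexicographically least one, for the second assertion.
\end{itemize}
In both cases, the tuples in $\chi(M)$ are pairwise inequivalent. Let $r$ be the largest integer such that $\chi$ has $r$-grids. Since $\chi$ is satisfiable, $r$ is well defined and $0\leq r\leq k$.

We begin with the lower bound. An $r$-grid of side $t$ gives $t^r$ pairwise inequivalent tuples over a set $Y$ of at most $kt$ elements. Apply Theorem~\ref{thm:core} to $Y$ and to $\varphi$ with the roles of $\xb$ and $\yb$ exchanged. We obtain a core $A$ of size at most $t\,h(t)$, where $h$ is small. Any two tuples of the grid are distinguished by some value of $\xb$, and therefore by one in $A^{|\xb|}$. So there are at least $t^r$ traces on $A$. Taking $t=\lfloor n/h(n)\rfloor$, we get
$$\pi_\varphi(n)\geq\lfloor n/h(n)\rfloor^r$$
for all large $n$. This is $n^{r-o(1)}$ in the dependent regime and $\Omega(n^r)$ in the thin regime.

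For the upper bound, let $|A|\leq n$ and let $W$ be a $\varphi$-core of $A$ of size $\Ot(n)$. At least $|S^\varphi(M)[A]|$ equivalence classes meet $W^k$. By Lemma~\ref{lem:grids}, for any choice of $U_1,\ldots,U_k\subseteq W$ we have $|\chi(M)|=\Ot(n^r)$. For the second assertion, take $U_i=W$ for all $i$. Then $\chi(M)$ contains one tuple from each of these classes, so $\pi_\varphi(n)=\Oh(n^r)$.

For the first assertion, we isolate representatives by sampling, as in~\cite{DEMMPT}. Let $\lambda=\lceil\log_2|W|\rceil+1$. Independently for each $i$, pick $j\in[\lambda]$ uniformly at random, and put each element of $W$ into $U_i$ independently with probability $2^{-j}$. For a subset of $W$ of size $\ell\geq1$, some $j\in[\lambda]$ satisfies $1/4<\ell2^{-j}\leq1/2$. Given this $j$, the set $U_i$ contains exactly one element of the subset with probability at least $\ell2^{-j}(1-\ell2^{-j})\geq1/8$. So this event has probability at least $1/(8\lambda)$.

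Now let $K\subseteq W^k$ be non-empty. Apply this estimate to $U_1$ and the set of first entries of the tuples in $K$. If exactly one entry is chosen, keep only the tuples beginning with it, and continue with $U_2$ and their second entries, and so on. We see that $U_1\times\cdots\times U_k$ contains exactly one tuple of $K$ with probability at least $(8\lambda)^{-k}$. By linearity of expectation over the equivalence classes, some choice of the sets $U_i$ gives
$$|S^\varphi(M)[A]|\leq(8\lambda)^k\,|\chi(M)|\leq n^{r+o(1)}.\qedhere$$
\end{proof}

For a thin class without an order, running the sampling argument in the thin regime places $\pi_\varphi(n)$ between $\Omega(n^r)$ and $\Oh(n^r\log^{|\yb|}n)$. For $r=|\yb|$, Theorem~\ref{thm:upper} removes the logarithms. We do not know whether they can always be removed.

\subsection{Classes with bounded cliquewidth, treewidth, or twin-width}\label{sec:width}

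We finish by proving Corollary~\ref{cor:width}. For $G\in\Cc$, let $G^*$ be the structure with domain $V(G)$, a relation $R$ consisting of the tuples that satisfy $\varphi$ in $G$, and a linear order specified below. The atomic formula $R(\xb,\yb)$ has the same growth function on $\Cc^*=\{G^*\colon G\in\Cc\}$ as $\varphi$ has on $\Cc$. By Theorem~\ref{thm:exact} and Lemma~\ref{lem:fw}, it suffices to choose the orders so that every graph class transduced by $\Cc^*$ has bounded flip-width.

In case (i) we use two standard facts~\cite{CE}. First, there are fixed $\MSO$-formulas that define every $G\in\Cc$, on a subset of the nodes, in some binary tree $T$ labelled from a fixed finite alphabet, with left and right children distinguished. Second, any class of graphs defined in such trees by fixed $\CMSO$-formulas has bounded cliquewidth. Order $V(G)$ by the preorder traversal of $T$. Then both relations of $G^*$ are $\CMSO$-definable in $T$, and finitely many colors can be absorbed into the labels. Hence every graph class transduced by $\Cc^*$ has bounded cliquewidth, and so bounded flip-width.

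In case (ii), the incidence graphs of the members of $\Cc$ have bounded treewidth, hence bounded cliquewidth~\cite{CE}. Take the tree $T$ for the incidence graph of $G$, with an additional label marking $V(G)$. Then $\varphi$ again translates to a $\CMSO$-formula over $T$, and the same argument applies.

In case (iii), the graphs in $\Cc$ can be linearly ordered so that the ordered graphs still have bounded twin-width, and transductions of binary structures preserve bounded twin-width~\cite{BKTW}. Use these orders. As $R$ is first-order definable, every graph class transduced by $\Cc^*$ has bounded twin-width, and so bounded flip-width. This proves Corollary~\ref{cor:width}.

\begin{thebibliography}{99}\small
\setlength{\itemsep}{0pt}

\bibitem{ADHMS} M.~Aschenbrenner, A.~Dolich, D.~Haskell, D.~Macpherson, and S.~Starchenko. Vapnik-Chervonenkis density in some theories without the independence property, I. \emph{Trans. Amer. Math. Soc.}, 368, 2016.

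\bibitem{BS} J.~T. Baldwin and S.~Shelah. Second-order quantifiers and the complexity of theories. \emph{Notre Dame J. Formal Logic}, 26, 1985.

\bibitem{BT} A.~Basit and C.-M. Tran. On the shatter function of semilinear set systems. arXiv:2501.10032, 2025.

\bibitem{BG} M.~Bonamy and C.~Geniet. $\chi$-boundedness and neighbourhood complexity of bounded merge-width graphs. Preprint, 2025.

\bibitem{BKTW} \'E.~Bonnet, E.~J. Kim, S.~Thomass\'e, and R.~Watrigant. Twin-width I: tractable FO model checking. \emph{J. ACM}, 69, 2022.

\bibitem{CCT} X.~Chen, Y.~Cheng, and B.~Tang. On the recursive teaching dimension of VC classes. In \emph{NIPS}, 2016.

\bibitem{CE} B.~Courcelle and J.~Engelfriet. \emph{Graph Structure and Monadic Second-Order Logic}. Cambridge University Press, 2012.

\bibitem{DEMMPT} J.~Dreier, I.~Eleftheriadis, N.~M\"ahlmann, R.~McCarty, M.~Pilipczuk, and S.~Toru\'nczyk. First-order model checking on monadically stable graph classes. In \emph{FOCS}, 2024.

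\bibitem{DMMPT} J.~Dreier, N.~M\"ahlmann, R.~McCarty, M.~Pilipczuk, and S.~Toru\'nczyk. Neighborhood complexity and radius-1 merge-width in monadically dependent graph classes. arXiv:2607.10941, 2026.

\bibitem{DMT} J.~Dreier, N.~M\"ahlmann, and S.~Toru\'nczyk. First-order model checking on monadically dependent graph classes. arXiv:2611.08143, 2026.

\bibitem{DT} J.~Dreier and S.~Toru\'nczyk. Merge-width and first-order model checking. In \emph{STOC}, 2025.

\bibitem{EK} S.~Eshel and I.~Kaplan. On uniform definability of types over finite sets for NIP formulas. \emph{J. Math. Log.}, 21, 2021.

\bibitem{FPSSZ} J.~Fox, J.~Pach, A.~Sheffer, A.~Suk, and J.~Zahl. A semi-algebraic version of Zarankiewicz's problem. \emph{J. Eur. Math. Soc.}, 19, 2017.

\bibitem{GPPT} J.~Gajarsk\'y, M.~Pilipczuk, W.~Przybyszewski, and S.~Toru\'nczyk. Twin-width and types. In \emph{ICALP}, 2022.

\bibitem{GPT} J.~Gajarsk\'y, M.~Pilipczuk, and S.~Toru\'nczyk. Stable graphs of bounded twin-width. In \emph{LICS}, 2022.

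\bibitem{GLN} P.~Gallot, N.~Lhote, and L.~T.~D. Nguyen. The structure of polynomial growth for tree automata/transducers and MSO set queries. Preprint, 2025.

\bibitem{GRS} R.~L. Graham, B.~L. Rothschild, and J.~H. Spencer. \emph{Ramsey Theory}. Wiley, second edition, 1990.

\bibitem{GT} M.~Grohe and G.~Tur\'an. Learnability and definability in trees and similar structures. \emph{Theory Comput. Syst.}, 37, 2004.

\bibitem{Haussler} D.~Haussler. Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik-Chervonenkis dimension. \emph{J. Combin. Theory Ser. A}, 69, 1995.

\bibitem{HLW} D.~Haussler, N.~Littlestone, and M.~K. Warmuth. Predicting $\{0,1\}$-functions on randomly drawn points. \emph{Inform. and Comput.}, 115, 1994.

\bibitem{Jiang} T.~Jiang. Compact topological minors in graphs. \emph{J. Graph Theory}, 67, 2011.

\bibitem{Li} Z.~Li. The optimal sample complexity of learning autoregressive chain-of-thought. arXiv:2607.07423, 2026.

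\bibitem{Mustafa} N.~H. Mustafa. A simple proof of the shallow packing lemma. \emph{Discrete Comput. Geom.}, 55, 2016.

\bibitem{NOdM} J.~Ne\v{s}et\v{r}il and P.~Ossona de Mendez. How many $F$'s are there in $G$? \emph{European J. Combin.}, 32, 2011.

\bibitem{Pabbaraju} C.~Pabbaraju. The optimal sample complexity of multiclass and list learning. Preprint, 2026.

\bibitem{PP} A.~Paszke and M.~Pilipczuk. VC density of set systems definable in tree-like graphs. In \emph{MFCS}, 2020. arXiv:2003.14177.

\bibitem{PST} M.~Pilipczuk, S.~Siebertz, and S.~Toru\'nczyk. On the number of types in sparse graphs. In \emph{LICS}, 2018.

\bibitem{Sauer} N.~Sauer. On the density of families of sets. \emph{J. Combin. Theory Ser. A}, 13, 1972.

\bibitem{Shelah} S.~Shelah. A combinatorial problem; stability and order for models and theories in infinitary languages. \emph{Pacific J. Math.}, 41, 1972.

\bibitem{Simon} P.~Simon. A note on stability and NIP in one variable. Preprint, 2021.

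\bibitem{Smolensky} R.~Smolensky. Well-known bound for the VC-dimension made easy. \emph{Comput. Complexity}, 6, 1997.

\bibitem{Torunczyk} S.~Toru\'nczyk. Flip-width: Cops and Robber on dense graphs. In \emph{FOCS}, 2023. arXiv:2302.00352.

\end{thebibliography}

\end{document}
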